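\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hind}{h-ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}

\title{Sharp counterexamples to the topological Hedetniemi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The topological Hedetniemi conjecture predicts that the mapping index of a product of two free $\Z/2$-polyhedra is the smaller of their indices. We disprove it: both factors may have arbitrarily large index while the product has index $3$. The constant $3$ is optimal, and the same holds for all cyclic $p$-groups and generalized quaternion $2$-groups, the groups for which the problem was open. We also show that the antipodal sphere $S^k$ is multiplicative only for $k\le1$. In contrast, the product formula for the homological index, known for $\Z/2$, is proved for $\Z/p$ with any prime $p$. Consequences for joins and for colorings of graphs and hypergraphs are given.
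\end{abstract}

\maketitle

\section{Introduction}

Hedetniemi's conjecture \cite{Hed} was the equality $\chi(H_1\times H_2)=\min\{\chi(H_1),\chi(H_2)\}$ for finite graphs. Before Shitov \cite{Shi} refuted it, Matsushita \cite{Mats} and Wrochna \cite{Wro} showed that it would imply
\begin{equation}\label{eq:conj}
\ind X\times Y=\min\{\ind X,\ind Y\}
\end{equation}
for the mapping index of polyhedra with free involutions. Wrochna stated \eqref{eq:conj} as a conjecture. It has outlived Shitov's examples, and also the recent examples of Raanes \cite{Raa}, where the chromatic number of the product stays bounded.

Daneshpajouh, Karasev and Volovikov \cite{DKV} verified \eqref{eq:conj} in several cases, for instance when one factor is a sphere. Their main result is the analogous formula for the homological index of $\Z/2$-polyhedra,
\begin{equation}\label{eq:hind}
\hind X\times Y=\min\{\hind X,\hind Y\}.
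\end{equation}
For $\Z/p$ with $p$ odd they obtained \eqref{eq:hind} up to an error of one. Their proof goes through the additivity of the index under joins, which fails for odd $p$ \cite{GG}. In Section~\ref{sec:hind} we use a duality argument instead, and prove \eqref{eq:hind} for every prime, together with its version for arbitrary coefficients.

Our main results concern \eqref{eq:conj} itself. For a non-trivial finite group $G$, let $T_G(n)$ be the least index of a product of two free $G$-polyhedra of index $n$, so that \eqref{eq:conj} reads $T_G(n)=n$. Bui and Daneshpajouh \cite{BD} call $G$ \emph{nice} if it is a cyclic $p$-group or a generalized quaternion $2$-group. They disproved \eqref{eq:conj} for all other groups and conjectured it for the nice ones. Daneshpajouh \cite{Dan} then showed that $T_G$ vanishes identically when $G$ is not nice, and asked whether at least $T_G(n)\to\infty$ when it is. We prove that for every nice group, and in particular for $\Z/2$,
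\begin{equation}\label{eq:main}
T_G(n)\le3\quad\text{for all }n,\qquad\qquad T_G(n)=3\quad\text{for }n>2|G|;
\end{equation}
see Theorem~\ref{thm:main}. We also prove $T_{\Z/2}(3)=2$, so \eqref{eq:conj} fails in the first case that was open. This answers Wrochna's question whether $S^2$ is multiplicative. The only value of $T_{\Z/2}$ that we leave undetermined is $T_{\Z/2}(4)\in\{2,3\}$.

The examples, built in Section~\ref{sec:constr}, are not explicit. We find both factors inside mapping spaces, in the spirit of the exponential graphs of \cite{ES} and of a suggestion in \cite{Wro}. Their indices are large for two unrelated reasons. For $Y$ the reason is complex $K$-theory, combined with Bousfield's work on $v_1$-periodicity. For $X$ it is Miller's theorem, formerly the Sullivan conjecture. The lower bound in \eqref{eq:main} is elementary and is proved in Section~\ref{sec:sharp}. Section~\ref{sec:graphs} returns to chromatic numbers.

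\section{Homological index of the product}\label{sec:hind}

\subsection{Conventions and definitions}

A \emph{$G$-polyhedron} is a non-empty finite simplicial complex with a free simplicial action of $G$. Every finite free $G$-CW complex is $G$-homotopy equivalent to one. Products carry the diagonal action. For any $G$-space $W$ we put $W_{hG}=EG\times_GW$. Until Subsection~\ref{sub:nice} the group is $G=\Z/p$ with $p$ prime, identified with the subgroup of $S^1\subset\mathbb C$ generated by $\zeta=e^{2\pi i/p}$. We write $\lambda$ for this character of $G$ and for the line bundles it defines.

\begin{definition}
For a $G$-module $M$, let $J(X;M)$ be the kernel of $H^*(G;M)\to H^*_G(X;M)$. The \emph{homological index} $\hind X$ is the largest $k$ with $H^k(G;\mathbb F_p)\not\subset J(X;\mathbb F_p)$.
\end{definition}

\subsection{Comparing chain complexes}

Write $X\preceq Y$ if there is an equivariant chain map $C_*(X;\Z)\to C_*(Y;\Z)$ commuting with the augmentations $\varepsilon$. Such maps from $C_*(X;\Z)$ to a free resolution of $\Z$ are unique up to homotopy, so $X\preceq Y$ implies $J(Y;M)\subset J(X;M)$.

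\begin{lemma}\label{lem:total}
Any two $\Z/p$-polyhedra satisfy $X\preceq Y$ or $Y\preceq X$.
\end{lemma}

\begin{proof}
First let $X/G$ and $Y/G$ be connected. Then an equivariant chain map $f$ in either direction has a degree, defined by $\varepsilon f=(\deg f)\varepsilon$ and invariant under chain homotopy. Consider the complexes
\[
\mathcal H=\Hom_G(C_*(X),C_*(Y)),\qquad \mathcal H'=\Hom_G(C_*(Y),C_*(X)),
\]
whose $0$-cycles are the chain maps. The chain groups are finitely generated free $\Z G$-modules. Hence
\[
\langle f,f'\rangle=\frac1p\sum_i(-1)^i\operatorname{trace}_{\Z}\bigl(f'f\mid C_i(X)\bigr)
\]
is a perfect integral pairing of $\mathcal H_k$ with $\mathcal H'_{-k}$, and the differentials are adjoint up to sign.

Fix a vertex $y_0\in Y$ and put $\tau(c)=\varepsilon(c)\sum_{g}gy_0$. This is a chain map of degree $p$, and $\langle\tau,f'\rangle=\deg f'$ for every chain map $f'$. The degrees of chain maps in $\mathcal H$ form a subgroup of $\Z$ containing $p$. If $X\not\preceq Y$, this subgroup is $p\Z$, and $f\mapsto(\deg f)/p$ is a homomorphism $H_0(\mathcal H)\to\Z$. By the universal coefficient theorem it equals $\langle\,\cdot\,,f'\rangle$ for some chain map $f'\in\mathcal H'$. Then $\deg f'=\langle\tau,f'\rangle=1$, so $Y\preceq X$.

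In general, take a $\preceq$-largest one among the preimages of the components of $X/G$ and $Y/G$. If it lies in $Y$ then $X\preceq Y$, and otherwise $Y\preceq X$.
\end{proof}

\begin{theorem}\label{thm:hind}
Let $p$ be any prime and let $X,Y$ be $\Z/p$-polyhedra. After possibly interchanging them, $J(X\times Y;M)=J(X;M)\supset J(Y;M)$ for all modules $M$. In particular, $\hind X\times Y=\min\{\hind X,\hind Y\}$.
\end{theorem}

\begin{proof}
Let $f$ witness $X\preceq Y$. The diagonal, the chain map $\mathrm{id}\otimes f$ and the projection give $X\preceq X\times X\preceq X\times Y\preceq X$.
\end{proof}

\section{Mapping index: the counterexamples}\label{sec:constr}

\subsection{Definition of the mapping index}

\begin{definition}
The \emph{mapping index} $\ind X$ is the least $k$ for which $X$ has a $G$-map to the $(k+1)$-fold join $E_kG=G*\dots*G$.
\end{definition}

We use its standard properties \cite{Mat}. It is monotone under $G$-maps and does not exceed the dimension. One may replace $E_kG$ by any $(k-1)$-connected $G$-polyhedron of dimension $k$.

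In this section spaces are considered up to weak equivalence and mapping spaces are derived. The universal cover of a loop space means that of its identity component.

\subsection{Maps to completed spheres}

Let $G$ act freely and linearly on $S^m$, where $m\ge2$ is odd if $p$ is odd. For odd $m$ we take scalar multiplication. Put $L^m=S^m/G$ and denote Bousfield--Kan $p$-completion by a hat. By the fibre lemma \cite[II.5]{BK} there is a fibration $\widehat S^m\to\widehat L^m\to BG$, and $L^m\to\widehat L^m$ is a mod $p$ homology equivalence.

\begin{definition}
A space over $BG$ is \emph{$m$-compressible} if its map to $BG$ lifts to $\widehat L^m$.
\end{definition}

Completion is used for the sake of the following standard compactness property.

\begin{lemma}\label{lem:compact}
Let $D$ be a countable simplicial complex over $BG$. If each finite subcomplex of $D$ lifts to $L^m$ up to homotopy, then $D$ is $m$-compressible.
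\end{lemma}

\begin{proof}
The space $\widehat L^m$ is the limit of the tower of fibrations $R_sL^m$ of \cite[I.4]{BK}, with $R=\mathbb F_p$. Its terms have finite homotopy groups, and the map to $BG$ factors through $R_0L^m$. Exhaust $D$ by finite subcomplexes $D_s$. The homotopy classes $D_s\to R_sL^m$ that induce the given class in $H^1(D_s;\mathbb F_p)$ form a finite non-empty set, so we can choose them compatibly for all $s$. Since $\Map(D,\widehat L^m)$ is the limit of the tower of fibrations $\Map(D_s,R_sL^m)$, these choices come from a map $D\to\widehat L^m$. It induces the given class in $H^1(D;\mathbb F_p)=\varprojlim H^1(D_s;\mathbb F_p)$.
\end{proof}

\begin{definition}
A space $W$ is \emph{negligible} if the inclusion of constant maps $\widehat S^m\to\Map(W,\widehat S^m)$ is a weak equivalence for all $m\ge2$.
\end{definition}

Mod $p$ acyclic spaces are negligible. We need two more known facts.

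\smallskip
(N1) \emph{A connected infinite loop space with torsion fundamental group is negligible.} Indeed, $\Map_*(B\Z/p,\widehat S^m)$ is weakly contractible by Miller's theorem \cite{Mil}, and McGibbon \cite{McG} proved that the $B\Z/p$-nullification of such an infinite loop space has contractible $p$-completion. This covers $K(\pi,i)$ for $i\ge2$, and $K(\pi,1)$ for torsion abelian $\pi$.

\smallskip
(N2) \emph{If $W\to W'$ has negligible homotopy fibres, then for any fibration over $W'$ with fibre $\widehat S^m$, pulling sections back to $W$ is a weak equivalence.} This is Zabrodsky's lemma (see \cite{Mil}), proved by induction over the skeleta of $W'$. In particular, $W$ is negligible if and only if $W'$ is. When $W'$ lies over $BG$, the same holds for $m$-compressibility.

\subsection{Periodization}

Fix a Moore space $V=S^d\cup_pe^{d+1}$ with $d$ large and an Adams map $\alpha\colon\Sigma^qV\to V$, $q>0$, inducing an isomorphism in $K$-theory \cite{Ada}. Suspending $\alpha$, we may assume that its cofibre $A$ is a $3$-connected double suspension. The \emph{$v_1$-periodic homotopy groups} of a pointed space $W$ are obtained from $\pi_*\Map_*(V,W)$ by inverting $\alpha$. They do not change on passing to connected covers, and they take fibrations to long exact sequences.

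For a simply connected $G$-polyhedron $E$, let $\eta\colon E\to\overline E$ be its $A$-nullification \cite{Bou94,Far}. The space $\Map_*(A,\overline E)$ is weakly contractible. The construction is functorial on unpointed spaces, so $G$ acts on $\overline E$ and $\eta$ is equivariant. Up to weak equivalence, $\overline E$ is obtained from $E$ by successively attaching countably many cones on suspensions of $A$. Hence $\overline E$ is simply connected with countable homotopy groups, and the homotopy fibre $F$ of $\eta$ is simply connected with $p$-torsion homotopy groups. We use two results of Bousfield's theory.

\smallskip
(B1) \emph{The map $\eta$ is an isomorphism on $v_1$-periodic homotopy groups} \cite[\S11]{Bou94}, \cite[\S4.6]{Bou01}.

\smallskip
(B2) \emph{A simply connected space with $p$-torsion homotopy groups and zero $v_1$-periodic homotopy groups has zero reduced complex $K$-homology.} In this form the statement is the case $n=1$ of \cite[Proposition~3.4]{BHM}.

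\begin{lemma}\label{lem:negl}
The universal cover of $\Omega^2\overline E$ is negligible.
\end{lemma}

\begin{proof}
Put $j=d+1$. The homotopy fibre of the $p$-th power map of $\Omega^j\overline E$ is $\Map_*(\Sigma V,\overline E)$. As $\Map_*(A,\overline E)$ is contractible, $\alpha$ makes this fibre equivalent to its own $q$-fold loop space. So it is an infinite loop space.

Let $W$ be the universal cover of $\Omega^j\overline E$ and let $\Phi$ be the homotopy fibre of the $p$-th power map $W\to W$. Then $\Phi$ is connected, $\pi_1\Phi=\pi_2W/p$, and the universal cover of $\Phi$ is that of $\Map_*(\Sigma V,\overline E)$. By (N1) and (N2), $\Phi$ is negligible. So the power map induces a self-equivalence of $\Map(W,\widehat S^m)$, and therefore $W$ is negligible if the infinite mapping telescope of the power map is. This telescope is simply connected with uniquely $p$-divisible homotopy groups, hence mod $p$ acyclic. Thus $W$ is negligible.

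Applying (N2) to $j-2$ path fibrations, we see that the $(j-1)$-connected cover of $\Omega^2\overline E$ is negligible. It is the fibre of the map from the universal cover of $\Omega^2\overline E$ to a simply connected Postnikov section. That section is negligible by (N1) and (N2), and one more application of (N2) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sections}
Let $\cY$ be a path component of the space of sections of a fibration with fibre $F$ over a finite complex. Then $\pi_1\cY$ is a $p$-torsion group, and the universal cover of $\cY$ has zero reduced $K$-homology.
\end{lemma}

\begin{proof}
Consider the following property of a space: at every base point, the groups $\pi_i$ with $i\ge1$ are $p$-torsion and the $v_1$-periodic homotopy groups vanish. By (B1) it holds for $F$, hence for every $\Omega^kF$. By the exact sequences, it passes from the base and the fibres of a fibration to the total space. Attaching a $k$-cell to the complex gives a restriction fibration between spaces of sections, whose non-empty fibres are equivalent to $\Omega^kF$. By induction $\cY$ has the property, and (B2) applies to its universal cover.
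\end{proof}

The next lemma is a soft form of the $K$-theoretic lower bounds for the index that go back to Stolz \cite{Sto}. A similar finiteness argument appears in \cite[\S4]{BHM}.

\begin{lemma}\label{lem:Y}
Let $\cY$ be a path-connected $G$-space satisfying the conclusion of Lemma~\ref{lem:sections}. Then $G$-polyhedra of arbitrarily large index have $G$-maps to $\cY$.
\end{lemma}

\begin{proof}
The group $\Gamma=\pi_1(\cY_{hG})$ is $p$-torsion, so it has a subgroup $\Z/p^r$ that maps onto $G$. By \cite{AS}, $K_1(B\Z/p^r)$ is an infinite torsion group, Pontryagin dual to the $p$-completed augmentation ideal of the representation ring of $\Z/p^r$. Inflation of representations is injective, so $K_1(B\Z/p^r)\to K_1(BG)$ is onto. The map $\cY_{hG}\to B\Gamma$ is a $K_*$-isomorphism, because its fibre is the universal cover of $\cY$. Hence $K_1(\cY_{hG})\to K_1(BG)$ is onto.

The image of the finitely generated group $K_1(E_nG/G)$ in $K_1(BG)$ is finite. Choose a class in $K_1(\cY_{hG})$ that maps outside this image. It comes from a finite complex mapping to $\cY_{hG}$. The induced $G$-cover of this complex has a $G$-map to $\cY$ and none to $E_nG$.
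\end{proof}

\subsection{Construction of the two factors}

Let $\Lambda E=\Map(S^1,E)$, with the action $(g\gamma)(z)=g\gamma(g^{-1}z)$. Constant loops give a $G$-map $E\to\Lambda E$. Recall that a map of connected spaces is $2$-connected if it is bijective on $\pi_1$ and surjective on $\pi_2$.

\begin{theorem}\label{thm:machine}
Let $E$ be a simply connected $G$-polyhedron. Suppose that the map given by constant loops factors up to homotopy as
\[
E_{hG}\longrightarrow Z\longrightarrow(\Lambda E)_{hG},
\]
where the first map is $2$-connected and $Z$ is not $m$-compressible. Then there is a $G$-polyhedron $X$ with $\ind X>m$ such that, for every $n$, there are a $G$-polyhedron $Y$ with $\ind Y\ge n$ and a $G$-map $X\times Y\to E$.
\end{theorem}

\begin{proof}
Replacing $E$ by the mapping path space of $\eta$, which is $G$-homotopy equivalent to it, we make $\eta$ a fibration. Put
\[
\cX=\{\gamma\in\Lambda E:\ \eta\circ\gamma\text{ is constant}\}.
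\]
This invariant subspace contains the constant loops. It fibres over $\overline E$ with fibre $\Lambda F$, so it is connected and has countable homotopy groups. It is the preimage of $\overline E\subset\Lambda\overline E$ under the fibration $\Lambda\eta$. Hence the homotopy fibre of $\cX\to\Lambda E$ is that of $\overline E\to\Lambda\overline E$, namely $\Omega^2\overline E$.

Take the Moore--Postnikov factorization
\[
\cX_{hG}\longrightarrow B\longrightarrow(\Lambda E)_{hG}
\]
in which the fibre of the first map is the universal cover of $\Omega^2\overline E$, and the fibre of the second has $\pi_i=0$ for $i\ge2$. The map $Z\to(\Lambda E)_{hG}$ has a lift to $B$ over $E_{hG}$. Up to weak equivalence $Z$ arises from $E_{hG}$ by attaching cells of dimension at least $3$, so the lift extends to $Z$. Therefore $B$ is not $m$-compressible. By Lemma~\ref{lem:negl} and (N2), neither is $\cX_{hG}$. By Lemma~\ref{lem:compact}, some finite complex mapping to $\cX_{hG}$ does not lift to $L^m$. Its $G$-cover $X$ satisfies $\ind X>m$ and has a $G$-map $X\to\cX$, $x\mapsto\gamma_x$.

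Let $t(x)\in\overline E$ be the constant value of $\eta\circ\gamma_x$. The maps $s\colon X\to E$ with $\eta s=t$ are the sections of a fibration over $X$ with fibre $F$. The group acts on them by $(gs)(x)=gs(g^{-1}x)$. The sections $s_z(x)=\gamma_x(z)$, $z\in S^1$, lie in one path component $\cY$ and satisfy $gs_z=s_{gz}$. So $\cY$ is invariant. Lemmas~\ref{lem:sections} and~\ref{lem:Y} give a $G$-map $Y\to\cY$ with $\ind Y\ge n$. It remains to note that the evaluation $X\times\cY\to E$ is equivariant.
\end{proof}

\subsection{Products mapping to the three-sphere}

\begin{theorem}\label{thm:three}
For every prime $p$ and every $n$ there are $\Z/p$-polyhedra $X$ and $Y$ of index at least $n$ with $\ind X\times Y\le3$.
\end{theorem}

\begin{proof}
Let $E=S^3$ be the unit quaternions, with $G\subset\mathbb C$ acting by left multiplication. The space $\Lambda S^3\cong S^3\times\Omega S^3$ is simply connected, and $G$ acts trivially on $H^2(\Lambda S^3;\Z)=\Z$ because the action extends to the circle. Since $H^3(G;\Z)=0$, a generator extends to a class $e\in H^2((\Lambda S^3)_{hG};\Z)$. Since $H^2(BG;\Z)\cong H^2(S^3_{hG};\Z)$, we may choose $e$ to vanish on $S^3_{hG}$.

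Let $\xi$ be the line bundle with $c_1(\xi)=e$, and let $Z$ be its circle bundle. Then $S^3_{hG}$ lifts to $Z$. The lift is $2$-connected, as the $G$-covers of both spaces are $2$-connected. By Theorem~\ref{thm:machine} it suffices to show that $Z$ is not $(2N-1)$-compressible for any $N\ge2$.

Suppose that it is. Let $\cK=K^0(-;\Z_p)$ be $p$-adic $K$-theory, which takes mod $p$ homology equivalences to isomorphisms. The class $(1-\lambda)^N$ vanishes on $L^{2N-1}$, hence in $\cK(\widehat L^{2N-1})$, hence in $\cK(Z)$. By the Gysin sequence,
\begin{equation}\label{eq:div}
(1-\lambda)^N=(1-\xi)\,y\qquad\text{for some }y\in\cK((\Lambda S^3)_{hG}).
\end{equation}

We test \eqref{eq:div} on finite complexes. Let $I=\{1,\dots,j\}\times G$ and $Q=(S^2)^I$, with $G$ permuting the factors. Fix a generator $\sigma\colon S^2\to\Omega S^3$ of $\pi_2$. For $(q_{i,g})\in Q$, let $\delta$ be the loop that runs through the pointwise product $\sigma(q_{1,g})\cdots\sigma(q_{j,g})$ on the arc from $g$ to $g\zeta$, for each $g\in G$. Sending $(q_{i,g})$ to the loop $z\mapsto z\delta(z)$ defines a $G$-map $Q\to\Lambda S^3$.

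All factors $S^2$ represent the same generator of $H_2(\Lambda S^3)$, and we orient them so that $e$ takes the value $1$. As $Q$ is simply connected, the kernel of $H^2(Q_{hG})\to H^2(Q)$ comes from $BG$. So the pullback of $\xi$ is the tensor product of the Hopf bundles of all factors, with the permutation action, twisted by a character of $G$.

The completion theorem \cite{AS} gives $\cK(Q_{hG})=K_G(Q)\otimes\Z_p$. Restrict to the fixed set $(S^2)^j$ and evaluate characters at $\zeta$. This is a ring homomorphism
\[
\rho\colon K_G(Q)\otimes\Z_p\longrightarrow\Z_p[\zeta][t_1,\dots,t_j]/(t_1^2,\dots,t_j^2),
\]
where $1+t_i$ is the $i$-th Hopf bundle. We claim that \emph{its image lies in the $\Z_p[\zeta]$-subalgebra generated by the elements $s_i=pt_i$.}

Filter $Q$ by the number of coordinates that differ from the base point. The quotients are wedges of the one-point compactifications $(\mathbb C^{I'})^+$, $I'\subset I$. Over the representation ring, their reduced equivariant $K$-groups are generated by the Bott classes for invariant $I'$ and by the transfers of the Bott classes for the other $I'$. These classes extend to $Q$ by means of the projections $Q\to(\mathbb C^{I'})^+$, so they generate $K_G(Q)$. Transfers are killed by $\rho$. An invariant subset has the form $I'=I_0\times G$, and then $\mathbb C^{I'}$ is a sum of regular representations. Its Bott class is sent to
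\[
\pm\prod_{i\in I_0}\Bigl(t_i\prod_{k=1}^{p-1}(1-\zeta^k)\Bigr)=\pm\prod_{i\in I_0}s_i .
\]
This proves the claim.

Put $s=s_1+\dots+s_j$. Then $\rho(\xi)=\omega\prod_i(1+t_i)^p=\omega\exp s$ with $\omega^p=1$, and \eqref{eq:div} becomes
\[
(1-\zeta)^N=(1-\omega\exp s)\,\rho(y).
\]
The constant terms show that $\omega\ne1$. Let $c_j(\omega)$ be the $j$-th derivative of $1/(1-\omega\exp x)$ at $x=0$. Since $s^j/j!=s_1\cdots s_j$, the coefficient of $s_1\cdots s_j$ in $\rho(y)$ is $(1-\zeta)^Nc_j(\omega)$. By the claim it lies in $\Z_p[\zeta]$, and hence so does $p^Nc_j(\omega)$. Now take the trace to $\mathbb Q_p$ and use
\[
\sum_{\omega^p=1,\ \omega\ne1}\frac1{1-\omega\exp x}=\frac p{1-\exp px}-\frac1{1-\exp x}=\sum_{k\ge1}(1-p^k)B_k\frac{x^{k-1}}{k!},
\]
where $B_k$ are the Bernoulli numbers. We obtain
\[
p^N(1-p^{j+1})\frac{B_{j+1}}{j+1}\in\Z_p\qquad\text{for every }j\ge1.
\]
For $j+1=2(p-1)p^N$ the number $B_{j+1}$ has $p$-adic valuation $-1$, by the von Staudt--Clausen theorem. This is a contradiction.
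\end{proof}

\subsection{Products mapping to the two-sphere}

\begin{theorem}\label{thm:two}
For every $n$ there are $\Z/2$-polyhedra with $\ind X\ge3$, $\ind Y\ge n$ and $\ind X\times Y\le2$.
\end{theorem}

\begin{proof}
Let $E=S^2$ be the unit imaginary quaternions. Let $U=\mathbb C\oplus\mathbb R^2$ carry the involution $(u,u')\mapsto(-u,u')$, and put $P=S^2\times U^+$. Choose $\nu\colon(\mathbb H\oplus\mathbb R^2)^+\to S^3$ with $\nu(\infty)=1$ that generates $\pi_6(S^3)=\Z/12$. For $w=(u,u')$ define
\[
\theta(x,w)=\nu(xu,u'),\qquad\varphi(x,w)=\theta(x,w)\,x\,\theta(x,w)^{-1}.
\]
The map $\theta\colon P\to S^3$ is invariant, $\varphi\colon P\to S^2$ is equivariant, and $\varphi(x,\infty)=x$. Attach $P\times[0,1]$ to $S^2$ by
\[
(x,w,0)\sim x,\qquad(x,w,1)\sim\varphi(x,w),\qquad(x,\infty,t)\sim x.
\]
The resulting free $G$-space $W$ is obtained from $S^2$ by attaching cells of dimension at least $5$.

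The projection $S^2\times S^1\to S^2$ extends to a $G$-map $W\times S^1\to S^2$. Indeed, send $(x,w,t,z)$ to $bxb^{-1}$, where
\[
b=\nu\Bigl(x\bigl(u+\tfrac{1-t}{t}\,z\mathbf j\bigr),\,u'\Bigr),
\]
with $b=1$ if $t=0$ or $w=\infty$. This is continuous because $u$ is orthogonal to $z\mathbf j$. So $Z=W_{hG}$ gives a factorization as in Theorem~\ref{thm:machine}, and it remains to show that $Z$ is not $2$-compressible.

We first compute the order of $\theta$. It is a pointed map on the Thom space $M$ of the orientable bundle $(S^2\times U)/G\to\mathbb RP^2$. We have $M\simeq(S^4\vee S^5)\cup e^6$, where the top cell is attached with degree $\pm2$ to $S^5$. The map $M\to S^6$, $[x,u,u']\mapsto(xu,u')$, has the regular value $(1,0)$ with a single preimage. Since $H^6(M;\Z)=\Z/2$, it is homotopic to the collapse onto the top cell. The kernel of the induced homomorphism $\pi_6(S^3)\to[M,S^3]_*$ is the image of $\pi_5(S^3)\oplus\pi_6(S^3)$. The second summand is multiplied by $\pm2$. The first has order two, so its image in $\Z/12$ consists of even elements. Hence $\theta$ has order exactly two in $[M,S^3]_*$.

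Suppose that $Z$ is $2$-compressible. Then there is a $G$-map $W\to\widehat S^2$, where $\widehat S^2$ is realized as the double cover of $\widehat L^2$. Let $h$ be its restriction to $S^2$. The map $\mathbb RP^2\to\widehat L^2$ induced by $h$ lies over $BG$, so it is an isomorphism in mod $2$ cohomology. By the Gysin sequence so is $h$, which is therefore a $2$-completion. Consider the map of pointed bundles over $\mathbb RP^2$
\[
\mathbb RP^2\times S^3\longrightarrow(S^2\times\widehat S^2)/G,\qquad([x],b)\longmapsto[x,h(bxb^{-1})].
\]
On fibres it is a Hopf map followed by $h$, so it induces $2$-localization of the finite groups $\pi_i(S^3)$, $i\ge4$.

The homotopy classes of fibrewise pointed maps from the $S^4$-bundle $P/G$ to either bundle form an abelian group, as $U^+$ is a double suspension. For the first bundle this group is $[M,S^3]_*$. By the five lemma, applied along the cells of $\mathbb RP^2$, the homomorphism to the second group is $2$-localization. So it does not kill $\theta$. But the image of $\theta$ is represented by $h\varphi$, and the map $W\to\widehat S^2$ is a null-homotopy of this class. This is a contradiction.
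\end{proof}

\section{Mapping index: the exact bound}\label{sec:sharp}

\subsection{Products of index two}

Cohomology is now integral unless indicated otherwise. We write $\tr\colon H^*(X)\to H^*(X/G)$ for the transfer and put $v=c_1(\lambda)\in H^2(X/G)$. This class vanishes exactly when $X$ has a $G$-map to $S^1$. It is the Bockstein of the monodromy $H_1(X/G)\to G$. Hence $v\ne0$ if and only if the monodromy is non-zero on some torsion class.

\begin{theorem}\label{thm:lower}
If $\Z/p$-polyhedra satisfy $\ind X\times Y\le2$, then $\min\{\ind X,\ind Y\}\le2p$.
\end{theorem}

\begin{proof}
We may assume that both indices are at least $2$. Passing to invariant components of largest index, we may also assume that $X$ and $Y$ are connected. Then $v\ne0$ on $X/G$, so some loop in $X/G$ has torsion homology class and monodromy $\zeta$. It lifts to a $G$-map $S^1\to X$ that is zero on rational $H_1$, because $H_1(X;\mathbb Q)^G=H_1(X/G;\mathbb Q)$. Using a mapping cylinder, we regard it as an invariant circle $C_X\subset X$. Choose $C_Y\subset Y$ in the same way, and put
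\[
W=(X\times C_Y)\cup(C_X\times Y).
\]
The diagonal of the torus $C_X\times C_Y$ is an invariant circle that is rationally null-homologous in $W$. So $v\ne0$ on $W/G$.

Let $f\colon X\times Y\to E=E_2G$ be a $G$-map. The transfer is onto in the top dimension, so $v=\tr e$ for some $e\in H^2(E)$. Let $\varphi$ and $\psi$ be the restrictions of $f$ to $X\times\{y_0\}$ and $\{x_0\}\times Y$. By the K\"unneth formula,
\[
f^*e=\varphi^*e\times1+1\times\psi^*e+\mu,\qquad\mu\in H^1(X)\otimes H^1(Y).
\]
The class $\mu$ comes from $H^1(X,C_X)\otimes H^1(Y,C_Y)$, so it vanishes on $W$. Omitting pullbacks along projections, we get
\[
v=\tr\varphi^*e+\tr\psi^*e\qquad\text{on }W/G.
\]
On $(X\times C_Y)/G$ the classes $v$ and $\tr\psi^*e$ come from the circle $C_Y/G$ and vanish. Hence $\tr\varphi^*e$ vanishes there too. This space is a circle bundle over $X/G$ with Euler class $\pm v$, so $\tr\varphi^*e=kv$ on $X/G$ for some integer $k$. Likewise $\tr\psi^*e=lv$ on $Y/G$. Since $v$ has order $p$ on $W/G$, we have $k+l\equiv1\pmod p$. By symmetry assume that $p\nmid k$.

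Let $\ell$ be the line bundle on $E$ with $c_1(\ell)=e$. Let $G$ cyclically permute the factors of $E^p$ and of $\ell^{\boxtimes p}$, and let $M$ be the circle bundle of $\ell^{\boxtimes p}\otimes\lambda^{-k}$. Over the fixed points of $E^p$ the group acts on the fibres by $\lambda^{-k}$. So $M$ is a free $G$-complex of dimension $2p+1$. Under the $G$-map $x\mapsto(\varphi(g^{-1}x))_{g\in G}$, the bundle $\ell^{\boxtimes p}$ pulls back to the norm of $\varphi^*\ell$, whose Chern class on $X/G$ is $\tr\varphi^*e=kv$. Thus this map lifts to a $G$-map $X\to M$.

For the same reason $kv=\tr e'$ on $M/G$, where $e'$ is the pullback of $e$ along one coordinate. The only obstruction to a $G$-map $M\to E_{2p}G$ is the pullback of a class in $H^{2p+1}(G;\pi)$, where $\pi=\pi_{2p}(E_{2p}G)$. By periodicity this class is $kv\cdot c$ with $c\in H^{2p-1}(G;\pi)$. Its pullback is $\tr(e'\cdot c|_M)=0$, because $c$ vanishes on the cover $M$. Hence $\ind X\le\ind M\le2p$.
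\end{proof}

\subsection{Nice groups, spheres and joins}\label{sub:nice}

The index grows by at most one from each skeleton to the next. So in the definition of $T_G(n)$ one may allow factors of index at least $n$; see \cite[Remark~2]{BD}.

\begin{theorem}\label{thm:main}
Let $G$ be a cyclic $p$-group or a generalized quaternion $2$-group. Then $T_G(n)\le3$ for all $n$, with equality for $n>2|G|$.
\end{theorem}

\begin{proof}
The group $G$ has a unique subgroup $G_0$ of order $p$. It is central and lies in every non-trivial subgroup. Induction from $G_0$ to $G$ preserves the index \cite[Lemma~2]{Dan}. The product of $G\times_{G_0}X$ and $G\times_{G_0}Y$ is a disjoint union of copies of $G\times_{G_0}(X\times Y)$. So Theorem~\ref{thm:three} gives the upper bound.

Every $G$-polyhedron $W$ satisfies
\[
\ind_{G_0}W\le\ind_GW\le[G:G_0]\ind_{G_0}W.
\]
The first inequality holds because $\dim E_kG=k$. For the second, a $G_0$-map $W\to E_kG_0$ gives a $G$-map to $\Map_{G_0}(G,E_kG_0)$. This polyhedron has dimension $k[G:G_0]$, and $G$ acts freely on it because $G_0$ does. By Theorem~\ref{thm:lower}, $\ind_GX\times Y\le2$ now forces one factor to have index at most $2p[G:G_0]=2|G|$.
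\end{proof}

A $\Z/2$-space is \emph{multiplicative} if, whenever a product of two $\Z/2$-polyhedra maps to it equivariantly, one of the factors does.

\begin{corollary}
The antipodal sphere $S^k$ is multiplicative if and only if $k\le1$. Moreover, $T_{\Z/2}(n)=n$ for $n\le2$, $T_{\Z/2}(3)=2$, and $T_{\Z/2}(n)=3$ for $n\ge5$.
\end{corollary}

\begin{proof}
The spheres $S^0$ and $S^1$ are known to be multiplicative \cite{Mats,Wro}. The rest follows from Theorems~\ref{thm:two} and~\ref{thm:main}.
\end{proof}

Csorba asked how far $\ind X*Y$ can fall below $\ind X+\ind Y+1$; see \cite[Question~2]{Dan}. As observed in \cite{Dan}, a bound on $T_G$ makes this gap unbounded.

\begin{corollary}
For every nice group $G$ and every $n$ there are $G$-polyhedra with $\ind X=\ind Y=n$ and $\ind X*Y\le n+4$.
\end{corollary}

\begin{proof}
Take $X$ and $Y$ with $\ind X\times Y\le3$. As in \cite{DKV}, cover the join by two invariant open sets that retract equivariantly to $X\sqcup Y$ and to $X\times Y$. Subadditivity gives $\ind X*Y\le n+3+1$.
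\end{proof}

\section{Chromatic numbers of categorical products}\label{sec:graphs}

\subsection{Graphs}

Poljak and R\"odl \cite{PR} asked whether $\chi(H_1\times H_2)$ must grow with $\min_i\chi(H_i)$. The negative answer is due to Raanes \cite{Raa}, who uses actions of $\Z/2p$ and states the bound $4$, which is optimal by \cite{ES}. Zeiss \cite[\S3.1]{Zei} reports that a corrected form of that argument gives the bound $5$. Theorem~\ref{thm:three} yields an independent proof of the bound $4$. It also shows that large indices of the box complexes $\mathcal B(H_i)$, which give the bounds $\chi(H_i)\ge\ind\mathcal B(H_i)+2$ of \cite[Theorem~5.9.3]{Mat}, do not force the product to have large chromatic number.

For free actions the following lemma goes back to Gao and Jackson \cite{GJ}. Our proof imitates a standard proof of Brooks' theorem. The \emph{length} of a word $a^kb^l$ is $|k|+|l|$.

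\begin{lemma}\label{lem:four}
Let $a,b$ be commuting homeomorphisms of a compact zero-dimensional metric space $\Sigma$, such that words of length $1$ or $3$ have no fixed points. Then the graph joining each $z$ to $a^{\pm1}z$ and $b^{\pm1}z$ has a continuous proper $4$-coloring.
\end{lemma}

\begin{proof}
If finitely many words have no fixed points in a clopen set, that set has a finite clopen partition whose parts are disjoint from their images under these words. Greedy choices can thus be made continuously, one part at a time.

The points fixed by some word of length $2$ form a closed invariant set $\Sigma_0$, on which the degree is at most $3$. Color $\Sigma_0$ greedily with four colors, and extend the coloring to a continuous function on $\Sigma$. The set $D$ of points sharing a color with a neighbor is clopen and misses $\Sigma_0$. So words of length $1$, $2$ and $3$ have no fixed points in $D$. Greedily choose a clopen set $I\subset D$ that is disjoint from its images under these words and is within distance $3$ of every point of $D$. Then $Q=I\cup aI\cup bI\cup abI$ induces a disjoint union of $4$-cycles.

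Erase the colors within distance $3$ of $Q$; what remains is proper. Greedily recolor the points at distance $3$, then $2$, then $1$. This is possible because each of them still has an uncolored neighbor. Now every point of $Q$ has at least two available colors, and a $4$-cycle can be colored from any lists of size two. Take the lexicographically first such coloring on each cycle.
\end{proof}

\begin{theorem}
For every $n$ there are finite graphs with $\ind\mathcal B(H_1),\ind\mathcal B(H_2)\ge n$ and $\chi(H_1\times H_2)\le5$. There are also finite graphs with $\chi(H_1'),\chi(H_2')\ge n$ and $\chi(H_1'\times H_2')\le4$.
\end{theorem}

\begin{proof}
Take $\Z/2$-polyhedra $X,Y$ of index at least $n$, with invariant metrics, and an equivariant map $f\colon X\times Y\to S^3$. Cover $S^3$ by five closed sets without antipodal pairs, and let $c(x,y)$ be the number of a set containing $f(x,y)$. For small $\epsilon>0$ we have $c(x,y)\ne c(x',y')$ whenever $x'$ and $y'$ are within $3\epsilon$ of $-x$ and $-y$ respectively.

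Triangulate $X$ invariantly with mesh at most $\epsilon$. Let $H_1$ be the graph on the vertices that joins $x$ to all $x'$ within $\epsilon$ of $-x$; it has no loops when $\epsilon$ is small. Define $H_2$ from $Y$ in the same way. Then $c$ properly colors $H_1\times H_2$. Every simplex $\sigma$ of $X$ is completely joined to $-\sigma$ in $H_1$. This gives an equivariant map $X\to\mathcal B(H_1)$, and likewise for $Y$, proving the first statement.

Let $\Sigma\subset\{1,\dots,5\}^{\Z^2}$ consist of the arrays whose entries differ at all offsets $(i,j)$ with $i,j\in\{\pm1,\pm3\}$. Lemma~\ref{lem:four} applies to the shifts by $(1,1)$ and $(1,-1)$. By compactness, the resulting color of an array depends only on its entries in $[-r,r]^2$, where $r\ge1$ is an absolute constant.

Following \cite{PR}, let $H^{(k)}$ be the graph of walks with $k$ edges in $H$, two walks being adjacent if they are the initial and final parts of a walk with $k+1$ edges. Given a proper coloring of $H^{(k+1)}$, color each walk in $H^{(k)}$ by the set of colors of its forward extensions. This shows that $\chi(H^{(k)})\le2^{\chi(H^{(k+1)})}$. Hence the chromatic numbers of $H_i'=H_i^{(2r)}$ tend to infinity with $n$.

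A pair of walks $(x_i)_{|i|\le r}$, $(y_j)_{|j|\le r}$ extends to a pair of two-way infinite walks, and the array $c(x_i,y_j)$ then lies in $\Sigma$. Its color does not depend on the extension. Adjacent vertices of $H_1'\times H_2'$ have extensions whose arrays differ by a shift $(\pm1,\pm1)$. So we have properly colored $H_1'\times H_2'$ with four colors.
\end{proof}

\subsection{Hypergraphs}

Let $B_{\mathrm{edge}}(\mathcal H)$ be the Alon--Frankl--Lov\'asz $\Z/p$-complex of a $p$-uniform hypergraph $\mathcal H$. The last corollary of \cite{DKV} gives the following bound under parity or divisibility assumptions, which are now unnecessary.

\begin{corollary}
Let $p$ be a prime, let $\mathcal H_1,\mathcal H_2$ be $p$-uniform hypergraphs with at least one edge each, and put $h=\min_i\hind B_{\mathrm{edge}}(\mathcal H_i)$. Then
\[
\chi(\mathcal H_1\times\mathcal H_2)\ge1+\left\lceil\frac{h+1}{p-1}\right\rceil .
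\]
\end{corollary}

\begin{proof}
The proof in \cite{DKV} establishes this unconditionally with $\hind B_{\mathrm{edge}}(\mathcal H_1)\times B_{\mathrm{edge}}(\mathcal H_2)$ in place of $h$. The two numbers agree by Theorem~\ref{thm:hind}.
\end{proof}

\end{document}
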